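\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\auth}{\operatorname{Aut}^{\rm hol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\loc}{L^1_{\rm loc}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}

\begin{document}

\title[Holomorphic automorphisms of cones]{Holomorphic automorphisms of cones\\ and a Koebe theorem in two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every holomorphic automorphism of a normal, 2-dimensional affine cone is algebraic, unless the cone is a cyclic or dihedral quotient of $\C^2$. The main step is a Koebe compactness theorem for univalent maps of the ball in $\C^2$ that commute with a primitive finite group.
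\end{abstract}

\maketitle

By a {\it cone} we mean a normal, complex, affine surface $X$ with a grading $\C[X]=\oplus_{m\geq 0}R_m$ such that $R_0=\C$. The first examples are the quotients $\C^2/G$ by finite subgroups $G\subset \GL_2(\C)$. As usual, we take $G$ to be unitary and free of pseudo-reflections.

If $G$ is irreducible, then every polynomial automorphism of $\C^2$ that commutes with $G$ is linear. Hence the regular automorphism group of $\C^2/G$ is $N(G)/G$, where $N(G)$ is the normalizer in $\GL_2(\C)$; see \cite{AZ, Bla, Kol}. This is the 2-dimensional case of a conjecture of Koll\'ar \cite[Conj.~2]{Kol}.

Here we study the group $\auth(X)$ of all holomorphic automorphisms. These have no degree, and they need not act birationally on a compactification. For $X=\C^2$ they form a huge group \cite{AL}. Nonetheless, most cones have no transcendental automorphisms at all.

The dividing line is primitivity, rather than irreducibility. A finite subgroup of $\GL_2(\C)$ is {\it monomial} if it preserves a union of 2 lines, and {\it primitive} otherwise. The primitive ones are those whose image in $\PGL_2(\C)$ is $A_4$, $S_4$ or $A_5$.

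\begin{thm}\label{cone.thm}
For a cone $X$, exactly one of the following holds.
\begin{enumerate}
\item Every holomorphic automorphism of $X$ is algebraic and preserves the grading.
\item $X\cong \C^2/G$ for a monomial group $G$, and $\auth(X)$ is infinite dimensional.
\end{enumerate}
\end{thm}

The hard case is that of the primitive quotients, where we prove more.

\begin{thm}\label{prim.thm}
Let $G\subset \GL_2(\C)$ be a finite, primitive subgroup without pseudo-reflections.
\begin{enumerate}
\item Every injective holomorphic map $\C^2\to \C^2$ that commutes with $G$ is linear.
\item $\auth(\C^2/G)=N(G)/G$.
\item No open subset of $\C^2/G$ is biholomorphic to $\C^2$.
\end{enumerate}
\end{thm}

No growth condition is imposed in (\ref{prim.thm}.1). Note also that $\C^2/G$ is dominated by $\C^2$, so its rigidity does not come from Kobayashi hyperbolicity.

For $G\subset \UU(n)$, let ${\mathcal S}(G)$ be the set of injective holomorphic maps $F$ from the unit ball to $\C^n$ that commute with $G$ and satisfy $F(0)=0$, $F'(0)={\rm id}$. We use the topology of locally uniform convergence. For $n=1$ the set ${\mathcal S}(\{1\})$ is compact by Koebe's theorem, and Cartan \cite{Car} observed that this fails for $n\geq 2$. Compactness is known under geometric restrictions, for example for convex or starlike maps; see \cite{GK}. In dimension 2, a finite symmetry group is enough.

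\begin{thm}\label{koebe.thm}
Let $n\geq 2$, and let $G\subset \UU(n)$ be a finite subgroup without pseudo-reflections. Then ${\mathcal S}(G)$ is compact iff $n=2$ and $G$ is primitive.
\end{thm}

In particular, for these groups the members of ${\mathcal S}(G)$ satisfy uniform growth and distortion bounds, and their images contain a fixed ball. The proof gives no explicit constants. It also does not decide whether (\ref{prim.thm}.2) extends to some primitive groups in higher dimensions.

The closest earlier results concern flows of complete {\em algebraic} vector fields on affine surfaces \cite{Bru, KKL}, and the abundance of holomorphic automorphisms of toric surfaces \cite{KLL}.

The idea of the proof is the following. From a non-normal sequence in ${\mathcal S}(G)$ we extract holomorphic discs $\gamma_j$ of size about $e^{T_j}$ that are disjoint from their $G$-translates. We show that this violates B\'ezout's theorem. We follow the approach of Eremenko and Sodin \cite{ES} to value distribution, and study the subharmonic function $u=\lim T_j^{-1}\log|\gamma_j|$. In Sections~\ref{sec.2}--\ref{sec.4} we prove that $u$ is harmonic except where it attains its minimum. The classical tools here are the islands theorem of Ahlfors \cite{Ahl}, Zalcman's lemma \cite{Zal} and the Wiman--Valiron method \cite{Hay}. In Section~\ref{sec.5} we count intersections near the minimum. The missing intersections force $\gamma_j$ to be very close to its translates, closer than the Jacobian of the original map allows.

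\section{Examples}

We start with some special cases, and then prove the negative parts of the theorems.

\begin{exmp}
Consider $X=(x^a+y^b+z^c=0)\subset\C^3$ for $2\leq a\leq b\leq c$. It is a monomial quotient only for $(2,2,c)$ and $(2,3,3)$. In all other cases its holomorphic automorphisms are graded. For instance,
$$
\auth(x^2+y^3+z^5=0)=\bigl\{(x,y,z)\mapsto (\lambda^{15}x,\lambda^{10}y,\lambda^6z)\bigr\}\cong \C^\times.
$$
\end{exmp}

\begin{exmp}[Monomial groups]\label{mon.exmp}
Assume that $G$ has no pseudo-reflections and preserves $(xy=0)$. It acts on $xy$ by a character $\chi$, and permutes the axes by a sign character $\varepsilon$. An element with $\chi(g)=1$ and $\varepsilon(g)=-1$ would be a reflection. Thus $\ker\chi\subset\ker\varepsilon$, and $\varepsilon=\chi^k$ for some $k\geq 1$. For any entire function $f_0$, set $f(z):=z^kf_0(z^{|G|})$. Then
$$
(x,y)\mapsto \bigl(xe^{f(xy)},\ ye^{-f(xy)}\bigr)
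$$
is an automorphism that commutes with $G$ and is tangent to the identity. So $\auth(\C^2/G)$ is infinite dimensional, and ${\mathcal S}(G)$ is not compact.
\end{exmp}

\begin{exmp}[Higher dimensions]\label{high.exmp}
Assume that $n\geq 3$ and $G\subset\UU(n)$ has no pseudo-reflections. Affine lines depend on $2n-2$ parameters. For $g\neq 1$, those that contain a pair $p\neq gp$ depend on at most $n$ parameters, and those that meet the fixed space of $g$ on at most $2n-3$. So the translates of a general line $\ell$ are disjoint. After scaling and a unitary coordinate change, $\ell=e_1+\C e_2$. Set
$$
\xi_N(x):=x_1^2e^{N(x_1-1+\delta)}e_2\qtq{and} F_N:={\rm id}+\sum_{g\in G} g\circ \xi_N\circ g^{-1}.
$$
We claim that, for small $\delta>0$ and $N\gg 1$, the map $F_N$ is injective on the unit ball $B$.

Let $U$ be the intersection of $B$ with a small ball around $e_1$, chosen so that $\re (g^{-1}x)_1\leq 1-c$ on $U$ for some $c>0$ and all $g\neq 1$. If $\delta\ll c$, then $({\rm id}-\xi_N)\circ F_N\to {\rm id}$ in $C^1(U)$. So $F_N$ is injective on $U$. Let $K\subset U$ be the cap $B\cap(\re x_1>1-2\delta)$. On the convex set $B\setminus GK$ we have $F_N\to{\rm id}$ in $C^1$, so $F_N$ is injective there too. Finally, $F_N(gK)$ lies within $O(\sqrt\delta)$ of $g\ell$. Hence a point with the same image as a point of $K$ lies in $U$. This proves the claim.

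Since $F_N\bigl((1-\delta/2)e_1\bigr)\to\infty$, the set ${\mathcal S}(G)$ is not compact.
\end{exmp}

\section{Curves disjoint from their translates}\label{sec.2}

\begin{say}[Conventions]\label{conv.say}
Both $S_4$ and $A_5$ contain $A_4$. So, until the end of Section~\ref{sec.6}, we set $V:=\C^2$ and fix a finite group $G\subset \UU(2)$ without pseudo-reflections, whose image in $\PGL_2(\C)$ is $A_4$. It has the following properties.
\begin{enumerate}
\item $G$ acts freely on $V\setminus\{0\}$, and it contains $-1$, the commutator of lifts of 2 distinct involutions of $A_4$.
\item The stabilizer of any point of $\p^1$ has index $\geq 4$. In particular, given 2 points of $\p^1$, some $g\in G$ moves both.
\end{enumerate}

A holomorphic map to $V$ is {\it separated} if its image is disjoint from its $g$-translate for every $g\neq 1$. Such a map omits $0$. It stays separated if we multiply it by a nonzero constant or precompose it with any holomorphic map.

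The image of $v\in V\setminus\{0\}$ in $\p^1$ is denoted by $[v]$, and $h^\#$ is the spherical derivative of $h$. In a {\it sequence of curves} the domains are discs that exhaust $\C$. Convergence is locally uniform unless stated otherwise, and we pass to subsequences without changing notation.
\end{say}

\begin{lem}\label{min.lem}
Let $\Omega\subset\C^2$ be bounded and open, and let $\Psi$ be a holomorphic map from a neighborhood of $\bar\Omega$ to $V\setminus\{0\}$. Then the minimum of $|\Psi|$ on $\bar\Omega$ is attained on $\partial\Omega$.
\end{lem}

Proof. Let $m$ be the minimum on $\partial\Omega$. If $\Omega\cap(|\Psi|<m)$ is nonempty, then $\Psi$ maps it properly to the ball of radius $m$. This map is finite, hence surjective, so $\Psi$ has a zero. \qed

\begin{lem}\label{lift.lem}
Let $\gamma_j$ be a sequence of separated curves such that $h_j:=[\gamma_j]$ converges to a nonconstant map $h:\C\to\p^1$. Then a subsequence of $\gamma_j/|\gamma_j(0)|$ converges to a map $\C\to V\setminus\{0\}$.
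\end{lem}

Proof. Tile the sphere $\p^1$ by the 12 closed faces of the rhombic dodecahedron; $A_4$ permutes them simply transitively. If 2 tiles meet, then a rotation in $A_4$ about a common vertex carries one to the other. The 4-valent vertices are the unit vectors $\pm e_i$ of ${\mathbb R}^3$, and the tiles through $\{e_1,-e_2\}$, $\{e_2,-e_3\}$ and $\{e_3,-e_1\}$ are pairwise disjoint.

By Ahlfors's theorem \cite{Ahl, Ber}, given 3 Jordan domains with disjoint closures, the preimage under $h$ of one of them has a bounded component. Thus there is a tile $Q$, a convex open neighborhood $N\supset Q$ that meets only the neighbors of $Q$, and a bounded component $I$ of $h^{-1}(N)$. After shrinking $N$, no critical value of $h|_{\bar I}$ lies on $G\cdot\partial N$. For large $j$ there are components $I_j$ of $h_j^{-1}(N)$ that converge to $I$.

On a disc containing $\bar I$, write $\gamma_j=e^{\phi_j}\sigma_j$, where the $\sigma_j$ converge to a nowhere zero lift of $h$. Let $g$ carry $Q$ to a neighbor, fixing their common vertex $p$. Set
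$$
Z_j:=\bigl\{(t,t')\in \bar I_j\times\bar I_j: h_j(t)=gh_j(t')\bigr\}\qtq{and}\ell_j:=\phi_j(t)-\phi_j(t').
$$
Then $Z_j$ is a finite cover of $\bar N\cap g\bar N$, unbranched near the boundary. On it $\gamma_j(t)=\rho_j\cdot g\gamma_j(t')$, where $\rho_j$ omits $0,1,\infty$ and $\log|\rho_j|=\re\ell_j+O(1)$. We apply Montel's theorem near each of the boundedly many boundary curves of $Z_j$. On such a curve $\re\ell_j$ either stays bounded, or tends uniformly to $+\infty$, or to $-\infty$.

By the argument principle, $\ell_j(Z_j)$ lies in the union of the convex hulls of the images of these curves. So
$$
\re\ell_j(Z_j)\subset(-\infty,-M_j]\cup[-C,C]\cup[M_j,\infty),\qtq{where} M_j\to\infty.
$$
Therefore $|\re\ell_j|\leq C$ on every connected component of $Z_j$ that meets the diagonal.

Take $t\in I_j$ with $h_j(t)\in gQ$. Join $h_j(t)$ to $p$ by a path in $N\cap gN$, and lift it to a path from $t$ to some $t_*$. Then lift its $g^{-1}$-image to a path that ends at $t_*$. This starts at a point $t'$ with $h_j(t')\in Q$, and $(t,t')$ is connected to $(t_*,t_*)$ in $Z_j$. Doing this for all neighbors of $Q$, we get a fixed compact set $K\subset I$ such that
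$$
\sup\nolimits_{I_j}\re\phi_j\leq \max\nolimits_K\re\phi_j+C.
$$
By Harnack's inequality, after multiplying the $\gamma_j$ by constants, a subsequence converges on $I$ to a nowhere zero map.

Let $E\subset\C$ be the preimage under $h$ of the $G$-orbits of the critical values of $h|_I$; it is discrete. Near any point of $\C\setminus E$ we can write $\gamma_j=\rho_j\cdot g\gamma_j\circ a_j$, where the $a_j$ converge to a map into $I$. Since $-1\in G$, we can take $g\neq 1$, and then $\rho_j$ omits $0,1,\infty$. So locally on $\C\setminus E$ the $\gamma_j$ either converge or tend to $\infty$. Since $\C\setminus E$ is connected, they converge. By the maximum principle they converge on $\C$, and the limit has no zeros by Hurwitz's theorem. \qed

\begin{say}[Wiman--Valiron limits]\label{wv.say}
Let $\gamma$ be a holomorphic map from a disc centered at $0$ to $V$. The function $M(s):=\log\max_{|t|=e^s}|\gamma(t)|$ is convex. Assume that its slopes lie in $[N,(1+\epsilon)N]$ for $|s-s_0|\leq L/N$, and that $M(s_0)$ is attained at $t_0$. Then $\beta(\tau):=\gamma(t_0e^{\tau/N})/|\gamma(t_0)|$ satisfies
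$$
|\beta(0)|=1\qtq{and}\log|\beta(\tau)|\leq\re\tau+\epsilon|\tau|\qtq{for}|\tau|\leq L.
$$
Given a sequence of such maps with $\epsilon\to 0$ and $L\to\infty$, Liouville's theorem shows that a subsequence converges to $e^\tau v$ for a unit vector $v$.
\end{say}

\begin{lem}\label{cross.lem}
Let $\alpha_j\to\alpha$ and $\beta_j\to e^\tau v$ be sequences of curves, where $v\neq 0$, the map $\alpha$ omits $0$, and $[\alpha]$ is nonconstant. Then there is a $g\neq 1$ such that $\alpha_j$ meets $g\beta_j$ for $j\gg1$.
\end{lem}

Proof. By (\ref{conv.say}.2) and Picard's theorem, $[\alpha]$ takes a value $g[v]$. We may assume that $g\neq 1$ since $-1\in G$. Then the equation $\alpha(t)=e^\tau gv$ has an isolated solution, and this persists under small perturbations. \qed

\section{Subharmonic limits}\label{sec.3}

We use the standard compactness properties of (pluri)subharmonic functions \cite[Sec.~3.2]{Hor}. A sequence that is locally bounded above either tends to $-\infty$ or has a subsequence $u_j\to u$ in $\loc$. In the second case the Riesz measures converge, and $\limsup u_j(t_j)\leq u(t)$ whenever $t_j\to t$. We call the last property Hartogs's lemma.

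\begin{say}[Set-up]\label{setup.say}
Let $\gamma_j$ be a sequence of separated curves and $T_j\to\infty$. Set $h_j:=[\gamma_j]$, and assume that
$$
u_j:=T_j^{-1}\log|\gamma_j|
$$
converges in $\loc(\C)$ to a nonconstant subharmonic function $u$.

A real number $c$ is a {\it singular level} if, along a subsequence, there are holomorphic maps $a_j$ from discs exhausting $\C$ to the domain of $\gamma_j$, such that
$$
(h_j\circ a_j)^\#\leq 2,\quad (h_j\circ a_j)^\#(0)=1\qtq{and} u_j(a_j(0))\to c.
$$
Let $J$ be a compact interval without singular levels. By Zalcman's lemma there is a constant $C$ such that, for $j\gg 1$ and every holomorphic map $a$ from the unit disc to $u_j^{-1}(J)$, we have
$$
(h_j\circ a)^\#(0)\leq C.
\eqno{(\ref{setup.say}.1)}
$$
\end{say}

\begin{lem}\label{jump.lem}
There is a $q>1$ with the following property. Let $c$ be a singular level and $u(t_1)<c$. Set $B(s):=\max\{u(t):|t-t_1|\leq e^s\}$, and define $s_0$ by $B(s_0)=c$. Then
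$$
B'(s_0+)\geq q\cdot B'(s_0-)>0.
$$
In particular, the singular levels have no accumulation point in $(\inf u,\infty)$.
\end{lem}

Proof. $B$ is convex and unbounded, with $B(-\infty)<c$. So $s_0$ exists and $B'(s_0-)>0$. The corresponding functions $B_j$ of the $u_j$ converge to $B$.

Assume that we have a sequence of pairs $(c,t_1)$ for which the ratio of the slopes tends to 1. For each pair choose a very large $j$, and let $a_j$ be as in (\ref{setup.say}). Apply (\ref{wv.say}) to $\gamma_j$, on the circle around $t_1$ where $B_j=u_j(a_j(0))$. Thus, after dividing $\gamma_j$ by $|\gamma_j(a_j(0))|$, one reparametrization converges to $e^\tau v$. By Lemma~\ref{lift.lem}, the reparametrization by $a_j$ converges to a curve $\alpha$ with $[\alpha]$ nonconstant. Since $\gamma_j$ is separated, this contradicts Lemma~\ref{cross.lem}. \qed

\begin{prop}\label{unif.prop}
If $t_j\to t_1$ and $u(t_1)>\inf u$, then $u_j(t_j)\to u(t_1)$.
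\end{prop}

Proof. If not, then by Lemma~\ref{jump.lem} there is an interval $J=[c,c+4\epsilon]$ without singular levels such that, along a subsequence, $u_j(t_j)\leq c$ and $c+4\epsilon<u(t_1)$. We look for a piece of $\gamma_j$ that contradicts Lemma~\ref{min.lem}.

Let $m(t,r)$ be the mean of $u_j$ on the boundary of the disc $D(t,r)$, and $n(t,r)$ the Riesz mass of $u_j$ in this disc. Thus $\partial m/\partial\log r=n$. Define $r_j$ by $m(t_j,r_j)=c+3\epsilon$; then $r_j\to 0$. Any limit of $u_j(t_j+r_jt)$ is bounded above on $\C$, hence it is the constant $c+3\epsilon$. So $u_j\leq c+4\epsilon$ on $D_j:=D(t_j,2r_j)$, and the mass of $D_j$ tends to 0.

Among the discs $D(t,r)\subset D_j$ with $u_j(t)\leq c$, choose one that maximizes
$$
m(t,r)-\sqrt{n(t,r)}.
$$
After an affine coordinate change it is $D(0,1)$. Set $m:=m(0,1)\geq c+2\epsilon$ and $N:=n(0,1)$. Then $N>0$ and $N\to 0$. Since $m(0,N^4)\geq m-4N\log(1/N)$, maximality gives that $n(0,N^4)=(1-o(1))N$. By Harnack's inequality, the Poisson integral of $u_j$ on $D(0,1)$ is $m+O(|t|)$ near $0$. In the coordinate $\zeta:=t/N^2$, the Poisson--Jensen formula now gives
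$$
(u_j-m_0)/N\to\log|\zeta|\qtq{in}\loc(\C),
\eqno{(\ref{unif.prop}.1)}
$$
where $m_0:=m(0,N^2)=m-o(\sqrt N)$.

We claim that $u_j>c$ on any given compact subset of $(\zeta\neq0)$, for $j\gg1$. Otherwise take a point $\zeta$ where this fails, and the disc of radius $|\zeta|/2$ around it. By (\ref{unif.prop}.1) this disc has mass $o(N)$ and boundary mean $m_0+O(N)$. That contradicts maximality.

So $u_j$ takes values in $J$ on annuli that exhaust $\C^\times$. By (\ref{setup.say}.1), we may assume that $h_j$ converges on $\C^\times$ to a constant $p$. Choose unitary coordinates $x,y$ on $V$ such that $p=(y=0)$. Then $T_ju_j=\log|x(\gamma_j)|+o(1)$ on $\C^\times$.

The function $x(\gamma_j)$ has a zero in $|\zeta|<1$, since otherwise $u_j(0)\geq m_0-o(1)>c$. Jensen's formula between the radii $1$ and $e$ then shows that $NT_j\geq 1-o(1)$. Thus, on $\C^\times$, the left side of (\ref{unif.prop}.1) is within $o(1)$ of a harmonic function, and the convergence there is locally uniform.

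Let $W:=(|\zeta|<2)\cap(u_j<m_0)$ and $R:=e^{m_0T_j}$. The boundary of $W$ lies in $1/2<|\zeta|<2$. On it $|\gamma_j|=R$ and $|y(\gamma_j)|=o(R)$. The last estimate then holds on all of $W$. Choose $g$ with $gp\neq p$. Then $|\gamma_j(\zeta)-g\gamma_j(\zeta')|\geq R/C$ on $\partial(W\times W)$. Its value at $(0,0)$ is at most $2e^{cT_j}=o(R)$, contrary to Lemma~\ref{min.lem}. \qed

\begin{cor}\label{harm.cor}
The set $(u>\inf u)$ is open, $u$ is continuous on it, and $u_j\to u$ locally uniformly there. Near any of its points where the value of $u$ is not a singular level, $\{h_j\}$ is normal and $u$ is harmonic.
\end{cor}

Proof. The first part follows from Proposition~\ref{unif.prop} and Hartogs's lemma, and normality from (\ref{setup.say}.1). Where $h_j$ converges, $u_j$ is locally within $O(1/T_j)$ of a harmonic function. \qed
\medskip

The next lemma is of a type familiar from free boundary problems; cf.\ \cite{CS}.

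\begin{lem}\label{tangent.lem}
Write $s:=\re\tau$. Let $v(\tau)$ be subharmonic near $0$, with $v(0)=0$ and $v\leq C|s|$. Then there are real numbers $\alpha\leq\beta$ such that $v(r\tau)/r\to\max(\alpha s,\beta s)$ in $\loc$ as $r\to0$.
\end{lem}

Proof. The functions $v_r:=v(r\tau)/r$ are precompact in $\loc$. Let $\beta$ be the limsup of $v/s$ as $\tau\to 0$ in $(s>0)$. Any limit $v_0$ of the $v_r$ satisfies $v_0\leq\beta s$ on this half-plane. If equality fails somewhere, it fails everywhere. Then, along a sequence $r\to 0$, we have $v_r-\beta s\leq-\delta$ on a fixed arc of the unit half-circle, and $v_r-\beta s\leq o(1)s$ on the whole boundary of the half-disc. The harmonic measure of the arc is at least $s/C$ near $0$. So $v\leq(\beta-\delta')s$ near $0$ for some $\delta'>0$, a contradiction. The same argument works for $s<0$, and $\alpha\leq\beta$ since $v_0$ is subharmonic. \qed

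\section{Limits of open embeddings}\label{sec.4}

\begin{defn}\label{pair.defn}
Let $f_j$ be injective, separated maps from balls exhausting $\C^2$ to $V$, and let $T_j\to\infty$. Assume that
$$
T_j^{-1}\log|f_j|\to u\qtq{and} T_j^{-1}\log|\det f_j'|\to\kappa\qtq{in}\loc(\C^2),
$$
where $u$ is plurisubharmonic and $\kappa$ is pluriharmonic. We call $(u,\kappa)$ a {\it limit pair.} Cauchy's estimates give that $\kappa\leq 2u$.

Limit pairs are preserved by affine coordinate changes, by positive multiples and, using diagonal sequences, by $\loc$-limits. Substituting $(z_1,\epsilon z_2)$ and letting $\epsilon\to0$, we see that $\bigl(u(z_1,0),\kappa(z_1,0)\bigr)$ is again a limit pair. A {\it limit pair on $\C$} is one that depends only on $t:=z_1$, and whose $u$ is nonconstant. For such a pair and for almost every $a$, a subsequence of $\gamma_j(t):=f_j(t,a)$ is as in (\ref{setup.say}). We fix such curves, and for $g\neq 1$ we set
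$$
w_j(t,t'):=T_j^{-1}\log|\gamma_j(t)-g\gamma_j(t')|.
$$
\end{defn}

The second dimension enters only through the next estimate.

\begin{lem}\label{thick.lem}
If $(t_j,t'_j)\to(t,t')$, then
$$
\liminf w_j(t_j,t'_j)\geq\max\bigl(\kappa(t)-u(t),\ \kappa(t')-u(t')\bigr).
$$
In particular, the $w_j$ are locally uniformly bounded.
\end{lem}

Proof. For a $2\times2$ matrix, $\|A^{-1}\|=\|A\|/|\det A|$. Fix $\epsilon>0$. By Hartogs's lemma and Cauchy's estimates, there is a $\delta>0$ such that, for $j\gg1$,
$$
\|(f_j')^{-1}\|\leq M_j:=e^{(u(t)-\kappa(t)+\epsilon)T_j}
$$
on the ball of radius $\delta$ around $(t_j,a)$. Lifting segments, we see that the image of $f_j$ contains the ball of radius $\delta/M_j$ around $\gamma_j(t_j)$. The point $g\gamma_j(t'_j)$ is not in this image. The other bound is symmetric. \qed

\begin{prop}\label{nosing.prop}
A limit pair on $\C$ has no singular level $c>\inf u$. Thus $u$ is harmonic and $\{h_j\}$ is normal on $(u>\inf u)$.
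\end{prop}

Proof. Assume that $c$ is such a level. Take $t_1,B,s_0$ as in Lemma~\ref{jump.lem}, and a point $t_0$ with $|t_0-t_1|=e^{s_0}$ and $u(t_0)=c$. We use the coordinate $\tau$ given by $t=t_1+(t_0-t_1)e^\tau$. Set $s:=\re\tau$ and $v:=u-c$.
\medskip

{\it Claim \ref{nosing.prop}.1.} There are $0<\alpha<\beta$ such that $v=v_0+o(|\tau|)$, where $v_0:=\max(\alpha s,\beta s)$.
\medskip

Proof. Since $v\leq B(s_0+s)-c$, Lemma~\ref{tangent.lem} gives that $v(r\tau)/r\to v_0$ in $\loc$, with $\alpha\geq B'(s_0-)>0$. Suppose that $\alpha=\beta$, and use the centers $t_0-r(t_0-t_1)$ in Lemma~\ref{jump.lem}. After rescaling, the corresponding convex functions converge to the smooth function $\alpha(e^s-1)$ as $r\to0$. So the ratio of their slopes at level $c$ tends to 1, which is impossible.

Next take any $r_k\to0$. By Corollary~\ref{harm.cor}, if $j=j(k)$ grows fast enough, then $(u_j(r_k\tau)-c)/r_k$ is within $o(1)$ of $v(r_k\tau)/r_k$. Apply Corollary~\ref{harm.cor} to the curves $e^{-cT_j}\gamma_j(r_k\tau)$, with $r_kT_j$ in place of $T_j$. Since $\inf v_0=-\infty$, the convergence to $v_0$ is locally uniform. \qed
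\medskip

Let $S_\pm$ be the sectors $\pm s>|\im\tau|/20$, truncated at a small radius. The singular level $c$ is isolated, and $\pm v>0$ on $S_\pm$. So on these sectors we may assume that $h_j\to h$, and we can write $v=\re\phi$ with $\phi$ holomorphic. At the vertex $\phi'$ tends to $\beta$ on $S_+$, and to $\alpha$ on $S_-$. Thus $\phi$ is injective on each sector, and we normalize it to tend to $0$ at the vertex. By (\ref{conv.say}.2) we can choose $g$ such that $gh\not\equiv h$ on each sector. Let $W_r$ be the rectangle $|s|\leq r$, $|\im\tau|\leq16r$.
\medskip

{\it Claim \ref{nosing.prop}.2.} For small $r$, there are no $\tau,\tau'\in W_r$ such that $|s|=r$, $v(\tau)=v(\tau')$ and $h(\tau)=gh(\tau')$.
\medskip

Proof. By (\ref{nosing.prop}.1), the first 2 conditions imply that $\tau,\tau'$ lie in the same sector. Write $\phi(\tau')=\phi(\tau)+ib$, where $b=O(r)$ is real. Let $x$ be a linear form that is nonzero on $h(\tau)$. Suitable branches of $T_j^{-1}\log x(\gamma_j)$ converge near $\tau$ to $c+\phi$. Suitable branches of $T_j^{-1}\log x(g\gamma_j)$ converge near $\tau'$ to $c+\phi-ib$. Here any imaginary constant can be achieved, since the branches differ by multiples of $2\pi i/T_j$.

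So near $\tau$ there are holomorphic maps $a_j\to a$ such that
$$
x(\gamma_j)=x(g\gamma_j\circ a_j),\quad a(\tau)=\tau'\qtq{and}\phi\circ a=\phi+ib.
$$
Since $\gamma_j$ is separated, $h_j$ and $gh_j\circ a_j$ agree nowhere. Their limits agree at $\tau$, hence identically, by Hurwitz's theorem. Thus $H:=h\circ\phi^{-1}$ satisfies $H(\zeta)=gH(\zeta+ib)$. This identity continues analytically to a disc that is independent of $r$. If it occurs for arbitrarily small $r$, then $H=gH$, contrary to the choice of $g$. \qed
\medskip

Fix $\mu$ with $\alpha<2\mu<\beta$, and write $s':=\re\tau'$. There is a $\delta>0$ such that
$$
\max\bigl(v_0(\tau),v_0(\tau')\bigr)-\mu(s+s')\geq 2\delta\max(|s|,|s'|).
$$
Set
$$
D_j:=c+\mu(s+s')-w_j\qtq{and} M(r):=\limsup_j\ \max_{|\tau|,|\tau'|\leq r}D_j.
$$
Then $M(r)<\infty$ by Lemma~\ref{thick.lem}. Also $M(r)\geq0$, since $\limsup w_j(0,0)\leq c$.

Consider the part of $\partial(W_r\times W_r)$ where $|s|=r$ or $|s'|=r$. By (\ref{nosing.prop}.2), near each of its points either the norms of $\gamma_j(\tau)$ and $g\gamma_j(\tau')$ grow at different rates, or their directions stay apart. So there $w_j\to c+\max(v(\tau),v(\tau'))$ uniformly, and $D_j\leq-\delta r$ for $j\gg1$. On the rest of the boundary, $D_j\leq M(32r)+o(1)$.

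The pluriharmonic function
$$
P:=\bigl(2r^2-\re(\tau^2+\tau'^2)\bigr)/(16r)^2
$$
is $\geq 0$ on $W_r\times W_r$. It is $\geq1$ on the second part of the boundary, and $\leq 1/64$ for $|\tau|,|\tau'|\leq r$. Now apply Lemma~\ref{min.lem} to $\gamma_j(\tau)-g\gamma_j(\tau')$, multiplied by the exponential of a suitable polynomial. We get that
$$
D_j\leq-\delta r+\bigl(M(32r)+\delta r+o(1)\bigr)P\qtq{on}W_r\times W_r.
$$
Hence, for all small $r$,
$$
\frac{M(r)}{r}\leq\frac12\cdot\frac{M(32r)}{32r}-\frac\delta2.
$$
Iterating this makes $M(r)$ negative, a contradiction. \qed

\section{Counting intersections on the lowest level}\label{sec.5}

\begin{prop}\label{zero.prop}
There is no limit pair on $\C$ such that
\begin{enumerate}
\item either $\inf u=0$ and $\kappa=0$,
\item or $u=\max(\alpha s,\beta s)$ and $\kappa=s$, where $s:=\re t$ and $\alpha\leq0<\beta$.
\end{enumerate}
\end{prop}

Proof. Assume the contrary, and write $T:=T_j$. By Corollary~\ref{harm.cor} and Proposition~\ref{nosing.prop}, $u$ is continuous on $\C$ and harmonic on $\Omega:=(u>0)$. We may assume that $h_j\to h$ on $\Omega$.

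Let $\mu_\sigma$ be the Riesz measure of $\max(u,\sigma)$. Then $\mu_0\neq0$ by Liouville's theorem, and $\mu_\sigma\to\mu_0$ as $\sigma\to0$. Fix a smooth function $\chi\geq0$, supported in a closed disc $K$, such that $\int\chi\, d\mu_0=1$.

If we are in case (2) with $\alpha=0$, we need a preliminary step. Dividing $\gamma_j$ by $e^{o(T)}$, we may assume that $|\gamma_j(t_*)|=1$ for some $t_*$ in the half-plane $H:=(s<0)$. Along a subsequence, one of the following holds.
\begin{enumerate}\setcounter{enumi}{2}
\item $\gamma_j$ converges on $H$ to a constant unit vector.
\item There are $t_j$ in a compact subset of $H$ such that $|\gamma_j'(t_j)|$ is bounded away from $0$ and $[\gamma'_j(t_j)]$ converges to a point $p$.
\end{enumerate}

Choose general unitary coordinates $x,y$ on $V$. Thus $x$ does not vanish identically on any $gh$, on any component of $\Omega$. In case (4), $x$ is also nonzero on the orbit of $p$. Set $x_g:=x(g\gamma_j)$.

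Let $a_j\in\C$ be such that $T^{-1}\log^+|a_j|\to\sigma\in[0,1]$. Every $\loc$-limit of $T^{-1}\log|x_g-a_j|$ is at most $\max(u,\sigma)$, with equality where $u\neq\sigma$. Taking Riesz measures gives the following information on the equation $x_g=a_j$.
\begin{enumerate}\setcounter{enumi}{4}
\item It has at most $CT$ solutions in $K$, and $o(T)$ solutions in any compact subset of $(u>\sigma)$.
\item If $\sigma>0$, the counting measure of its solutions, divided by $T$, tends to $\mu_\sigma$.
\item In case (4), it has $o(T)$ solutions in any compact subset of $H$.
\end{enumerate}
In (7) only $\sigma=0$ needs comment. Then the limit is $\leq 0$ on $H$, and it attains the value $0$ there by Cauchy's estimate. So it vanishes on $H$. Since the $a_j$ are arbitrary, these statements are uniform in $a_j$.

Fix $g\neq1$, and let $Z$ be the curve $x_1(t)=x_g(t')$ in $\C^2$. We denote this common value again by $x$. On $Z$, the function $w:=w_j$ equals $T^{-1}\log|y(\gamma_j(t))-y(g\gamma_j(t'))|$. It is harmonic since $\gamma_j$ is separated. Set $Y:=\chi(t)\chi(t')$ and
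$$
I_g(\sigma):=\frac1{2\pi T^2}\int_0^{2\pi}\ \sum_{Z\cap(x=e^{\sigma T+i\theta})}Y\, w\ d\theta.
$$
We estimate $I_g(\eta)$ from both sides, for small $\eta>0$. In what follows $\eta$ is fixed while $j\to\infty$, and the constants $C$ do not depend on $\eta$.
\medskip

{\it Claim \ref{zero.prop}.8.} $\limsup_j I_g(\eta)\leq C\eta^{3/2}$.
\medskip

Proof. By Hartogs's lemma, $w\leq\max(u(t),u(t'))+o(1)$. So $\limsup I_g(0)\leq0$ by (5).

Set $\psi:=(\eta-T^{-1}\log^+|x|)^+$, and let $Z^*$ be the part of $Z\cap(K\times K)$ where $\psi>0$. We use the metric induced from $\C^2$, in which $\nabla Y$ and $\Delta Y$ are bounded. Expanding the identity $\int_Zw\,\Delta(Y\psi)=0$ gives
$$
|I_g(\eta)-I_g(0)|\leq\frac CT\int_{Z^*}|w|\cdot\bigl(|\nabla\psi|+\eta\bigr).
\eqno{(\ref{zero.prop}.9)}
$$
The area of a subset of $Z$ is the sum of the areas of its 2 projections, counted with multiplicity. By (5), the projections of $Z^*$ have at most $CT$ sheets, and $x$ has at most $CT^2$ sheets on $Z^*$. Hence
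$$
\operatorname{area}(Z^*)\leq CT\qtq{and}\int_{Z^*}|\nabla\psi|^2\leq C\eta T.
$$
Since $w$ is bounded, by the Cauchy--Schwarz inequality it is enough to show that $|w|\leq C\eta$ outside a subset of $Z^*$ of area $o(T)$.

Consider the subset where $u(t)\geq2\eta$. Its first projection lies in a set of area $o(1)$, since $T^{-1}\log|x_1|\to u$ in $\loc(\Omega)$. Its second projection has $o(T)$ sheets by (5). So its area is $o(T)$, and the same holds for the subset where $u(t')\geq2\eta$. On the rest of $Z^*$, Lemma~\ref{thick.lem} gives
$$
\max\bigl(\kappa(t),\kappa(t')\bigr)-3\eta\leq w\leq3\eta.
$$
This suffices, except in case (2) with $\alpha=0$, at the points where $\re t,\re t'\leq-\eta$. If (3) holds, then $w\to0$ at these points, since $G$ acts freely on $V\setminus\{0\}$. If (4) holds, then they form a set of area $o(T)$ by (7). \qed
\medskip

For the lower bound, consider a pair $(t,t')$ with $u(t)=u(t')=\eta$. If $h(t)\neq gh(t')$, then $w\to\eta$ along any sequence that converges to $(t,t')$. Otherwise $\liminf w\geq\kappa(t)-\eta$ by Lemma~\ref{thick.lem}. By (\ref{conv.say}.2), the second case occurs for at most $|G|/4$ elements $g$. Since $\kappa(t)\leq2\eta$, we get from (6) that
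$$
\liminf_j\sum_{g\neq1}I_g(\eta)\geq\iint Y\cdot\Bigl((|G|-1)\eta-\frac{|G|}4\bigl(2\eta-\kappa(t)\bigr)\Bigr)\,d\mu_\eta(t)\,d\mu_\eta(t').
$$
Here $\int\chi\kappa\,d\mu_\eta\geq-C\eta^2$. This is clear in case (1), and also if $\alpha=0$. If $\alpha<0$, then $2\pi\mu_\eta$ has density $\beta$ on the line $s=\eta/\beta$ and density $|\alpha|$ on the line $s=\eta/\alpha$, so the terms of order $\eta$ cancel.

The right hand side is therefore at least $(|G|/2-1)\eta-o(\eta)$ as $\eta\to0$. This contradicts (\ref{zero.prop}.8). \qed

\begin{cor}\label{none.cor}
There is no limit pair on $\C$ such that $0\leq u\leq e^{\re t}$ and $\kappa=\re(be^t)$ for some $b\in\C$.
\end{cor}

Proof. If $b=0$, this is (\ref{zero.prop}.1). Otherwise, after a translation, $\kappa=\re e^t$ and $0\leq u\leq Ce^{\re t}$. Since $2u\geq\kappa$, Proposition~\ref{nosing.prop} shows that $u$ is positive and harmonic on the strip $|\im t|<\pi/2$. The map $e^t$ identifies this strip with a half-plane. By the Herglotz representation, as $a\to+\infty$, the functions $e^{-a}u(t+a)$ converge on the strip to $\beta\re e^t$, for some $\beta\geq1/2$.

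The same operation leaves $\kappa$ and the bounds on $u$ unchanged. Passing to a limit, we may thus assume that $u=\beta\re e^t$ on the strip. By continuity, $u=0$ on the line $\im t=\pi/2$. Write $t=i\pi/2-i\tau$. The maximum principle on half-discs gives that $u\leq C|\re\tau|$ near $\tau=0$, and $\kappa=\re\tau+O(|\tau|^2)$. Lemma~\ref{tangent.lem} now yields a limit pair as in (\ref{zero.prop}.2). \qed

\section{Normal families}\label{sec.6}

Let $B_R\subset\C^2$ denote the ball of radius $R$.

\begin{lem}\label{exist.lem}
Let $F_j:B_R\to V$ be injective holomorphic maps that converge near $0$ to a map with invertible differential. Assume that they all commute with $G$, or are all separated. If $\{F_j\}$ is not locally bounded, then there is a limit pair on $\C$ such that $u\leq e^{\re t}$ and $\kappa=\re(be^t)$.

The maps $f_j$ that define it are affine reparametrizations of restrictions of the $F_j$ to sets that avoid a fixed neighborhood of $0$.
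\end{lem}

Proof. We may assume that $\sup_{B_r}|F_j|\to\infty$ for some $r<R$. Let $\Lambda_j$ be branches of $\log\det F_j'$ that are bounded near $0$. Fix $A\geq1$ and set
$$
\Phi_j:=\max\bigl(1,\log|F_j|,A|\Lambda_j|\bigr),\quad Y_j:=\sup\nolimits_{B_r}\Phi_j,\quad\epsilon_j:=(\log Y_j)^{-1/2},\quad c_j:=Y_j^{\epsilon_j/2}.
$$
Then $\epsilon_j\to0$ and $c_j\to\infty$. Fix $r<r'<R$, and let $p_j$ minimize $|p|+c_j\Phi_j(p)^{-\epsilon_j}$ on $\bar B_{r'}$. Set
$$
T_j:=\Phi_j(p_j)\qtq{and}\rho_j:=\epsilon_jc_jT_j^{-\epsilon_j}.
$$
The minimum is at most $r+1/c_j$. It follows that $|p_j|\leq r+o(1)$, $T_j\geq Y_j^{1/3}$, $\rho_j\to0$ and $\log\rho_j=o(T_j)$. Since $T_j\to\infty$, the $p_j$ avoid a neighborhood of $0$ that does not depend on $A$. Minimality says that
$$
\bigl(\Phi_j(p)/T_j\bigr)^{-\epsilon_j}\geq1-\epsilon_j(|p|-|p_j|)/\rho_j.
$$
Choose unitary maps $U_j$ with $U_je_1=p_j/|p_j|$, and substitute $p=p_j+\rho_jU_jz$. We get that $\Phi_j/T_j\leq e^{\re z_1}+o(1)$ locally uniformly, and $\Phi_j/T_j=1$ at $z=0$.

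The maps $f_j(z):=F_j(p_j+\rho_jU_jz)$ are separated on balls that exhaust $\C^2$. In the equivariant case, this holds since a small ball around $p_j$ is disjoint from its translates. We may assume that $\Lambda_j/T_j$ converges to an entire function $\lambda(z)$. By Cauchy's estimates, $T_j^{-1}\log|f_j|$ does not tend to $-\infty$. So we obtain a limit pair with
$$
u\leq e^{\re z_1},\quad\kappa=\re\lambda\qtq{and}A|\lambda|\leq e^{\re z_1}.
$$
If $A|\lambda(0)|=1$, then $\lambda=be^{z_1}$ with $b\neq0$. Otherwise $u(0)=1$, by Hartogs's lemma. If the second case occurs for every $A$, we let $A\to\infty$ and get a limit pair with $\kappa=0$ and $u(0)=1$.

Finally we restrict to $z_2=0$ as in Definition~\ref{pair.defn}. In both cases $u$ is nonconstant, since it is positive somewhere and $u\leq e^{\re t}$. \qed

\begin{thm}\label{vitali.thm}
Let $F_j:B_R\to V$ be injective holomorphic maps that commute with $G$. If they converge near $0$ to a map with invertible differential, then they converge on $B_R$ to an injective map.
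\end{thm}

Proof. By the theorems of Vitali and Hurwitz, it is enough to show that $\{F_j\}$ is locally bounded. For every $\delta>0$ there is a $c>0$ such that $F_j(B_\delta)\supset B_c$ for $j\gg1$. Hence $|F_j|\geq c$ outside $B_\delta$. A limit pair given by Lemma~\ref{exist.lem} would thus have $u\geq0$, contrary to Corollary~\ref{none.cor}. \qed

\begin{say}[Proof of (\ref{prim.thm}.1--2)]
Let $F:V\to V$ be injective, holomorphic and equivariant. Then $F(0)=0$ and $F'(0)$ is a nonzero scalar, which we may take to be $1$. Assume that $F={\rm id}+\xi+\cdots$, where $\xi\neq0$ is homogeneous of degree $k+1\geq2$. Since
$$
m^{1/k}F(m^{-1/k}v)=v+\xi(v)/m+o(1/m),
$$
the $m$th iterates of these maps converge near $0$ to the time 1 flow of the vector field $\xi$. By Theorem~\ref{vitali.thm}, this flow extends to an injective map $\Theta:V\to V$.

The form $\det(v,\xi(v))$ vanishes on a $G$-orbit of lines, hence on at least 4 lines. Each of these is preserved by $\Theta$. The restriction of $\Theta$ to it is an injective entire function with derivative 1 at $0$, so it is the identity. If $\ell$ is any other line through $0$, then $[\Theta|_\ell]$ omits 4 values by injectivity. So it is constant, and $\ell$ is also preserved. Thus $\Theta={\rm id}$, contradicting $\xi\neq0$. This proves (1) for our $G$, hence for every group that contains it.

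Now let $G$ be any group as in the theorem. A holomorphic automorphism of $V/G$ lifts to the universal cover $V\setminus\{0\}$ of the smooth locus. The lift extends to an automorphism $F$ of $V$ that normalizes $G$. Then $F'(0)\in N(G)$, and $F'(0)^{-1}F$ commutes with $G$. So (2) follows from (1). \qed
\end{say}

\begin{say}[Proof of (\ref{prim.thm}.3)]
An open embedding $\C^2\to V/G$ misses the singular point, so it lifts to an injective, separated map $F:\C^2\to V$. The maps $F_j(z):=F(z_1,z_2+z_1^j)$ converge to $F$ near $0$. They are not uniformly bounded on $B_2$, since $F$ is unbounded on the line $z_1=1$.

Take the limit pair given by Lemma~\ref{exist.lem}. By Corollary~\ref{none.cor}, $\inf u<0$. By Proposition~\ref{nosing.prop}, near the level set $(u=0)$ the function $u$ is harmonic and we may assume that $h_j$ converges. Choose a point $t_0$ of this set where $\nabla u\neq0$. Write $u=\re\phi$ near it, and choose $t_j\to t_0$ with $|\gamma_j(t_j)|=1$. Then, along a subsequence,
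$$
\gamma_j\bigl(t_j+\tau/(T_j\phi'(t_0))\bigr)\to e^\tau v.
$$
These curves lie in the image of $F$. So does the restriction of $F$ to a line on which $[F]$ is nonconstant. By Lemma~\ref{cross.lem}, $F$ is not separated, a contradiction. \qed
\end{say}

\begin{say}[Proof of Theorem~\ref{koebe.thm}]
By Examples~\ref{mon.exmp}--\ref{high.exmp}, it remains to prove compactness for primitive $G\subset \UU(2)$. We may assume that $G$ is as in (\ref{conv.say}). By Theorem~\ref{vitali.thm}, it is enough to show that every sequence $F_j\in{\mathcal S}(G)$ is bounded near $0$.

If not, then along a subsequence there are $r_j\to0$ such that $\max_{|v|=r_j}|F_j|=2r_j$. The maps $F_j(r_jv)/r_j$ are bounded on $B_1$. By Theorem~\ref{vitali.thm}, a subsequence converges on $V$ to an injective, equivariant map $F$ with $F'(0)={\rm id}$ and $\max_{|v|=1}|F|=2$. This contradicts (\ref{prim.thm}.1). \qed
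\end{say}

\section{Other cones}

\begin{lem}\label{ell.lem}
Let $L$ be a line bundle of negative degree on an elliptic curve. Let $\gamma:\C\to L$ be a proper, injective holomorphic map that meets the zero section only at $t=0$. Then the image of $\gamma$ is a fiber.
\end{lem}

Proof. $L$ is the quotient of $\C^2$ by a lattice $\Lambda\subset\C$, acting as
$$
(h,w)\mapsto\bigl(h+\lambda,\ \chi(\lambda)e^{-a\bar\lambda h-a|\lambda|^2/2}w\bigr),\qtq{where}a>0,\quad|\chi(\lambda)|=1.
$$
The function $|w|e^{a|h|^2/2}$ is a norm on $L$. Lift $\gamma$ to $\bigl(h(t),w(t)\bigr)$, and write $w=t^me^{\phi(t)}$. Assume that $h$ is nonconstant.

We apply (\ref{wv.say}) to the entire map $(h^2,\phi)$. For any $\epsilon$ and $L$, its hypothesis holds at arbitrarily large radii. Indeed, otherwise the slope of $M$ would grow exponentially as a function of $M$, and $M$ would become infinite at a finite radius. So there are $t_k\to\infty$, $N_k\geq 1/2$ and $R_k\geq|t_k|/C$ such that
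$$
R_k^{-1}\cdot(h^2,\phi)\bigl(t_ke^{2\tau/N_k}\bigr)\to e^{2\tau}(v_1,v_2)\neq0.
$$
Properness gives that $\re(v_2e^{2\tau})+\frac a2|v_1e^{2\tau}|\geq0$ for all $\tau$. Hence $v_1\neq0$.

Set $M_k:=h(t_k)$; then $M_k\to\infty$. We can use $\zeta:=h/M_k$ as a coordinate on compact subsets of the slit plane. There $\log w=M_k^2\psi_k(\zeta)$, where $\psi_k\to b\zeta^2$ for some $b\in\C$. Choose $\lambda\in\Lambda$ such that $2b\lambda+a\bar\lambda\neq0$. The points with coordinates $\zeta$ and $\zeta+\lambda/M_k$ have the same image in $L$ iff
$$
M_k\bigl(\psi_k(\zeta+\lambda/M_k)-\psi_k(\zeta)\bigr)+a\bar\lambda\zeta\in M_k^{-1}(c_\lambda+2\pi i\Z),
$$
where $c_\lambda$ is a constant. The left side converges to $(2b\lambda+a\bar\lambda)\zeta$. Along a subsequence, the sets on the right become dense in a line through $0$. So there are solutions for $k\gg1$, contradicting injectivity. \qed

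\begin{say}[Proof of Theorem~\ref{cone.thm}]
We may assume that the $\C^\times$-action given by the grading is faithful. The complement $X^*$ of the vertex is a Seifert $\C^\times$-bundle over a compact orbifold curve. We use the following well known alternatives; see \cite{Pin, FZ}. If the orbifold Euler characteristic is positive, then $X\cong\C^2/G$. Otherwise $X$ is singular, and $X^*$ has a finite \'etale cover $L^*$, the complement of the zero section in a negative line bundle $L$ over a smooth, projective curve of genus $\geq1$. The fibers of $L^*$ map onto the orbits.

Monomial quotients were treated in Example~\ref{mon.exmp}. For a primitive quotient, $\auth(X)=N(G)/G$ by Theorem~\ref{prim.thm}. The identity component of this group is given by the scalars, so it is central. Thus every automorphism commutes with the given $\C^\times$-action.

In the remaining case, take $F\in\auth(X)$; it fixes the vertex. Let $O\subset X^*$ be an orbit. A component of the preimage of $F(O)$ in $L^*$ is a closed, embedded copy of $\C^\times$. One of its ends goes to infinity, and the other to the zero section. Since the zero section is contractible, we get a map $\C\to L$. Its image is a fiber, by Lemma~\ref{ell.lem} in genus 1, and by Liouville's theorem in genus $\geq2$.

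Hence $F$ maps orbits to orbits. An automorphism of $\C^\times$ that preserves the ends is linear, so $F$ commutes with the $\C^\times$-action on general orbits, hence everywhere. Thus $F^*$ preserves the spaces of homogeneous holomorphic functions, which are the $R_m$. \qed
\end{say}

\end{document}
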